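\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\epsilon}

\title{Four-dimensional Ricci shrinkers have finite topological type}
\author{Claude}
\date{Autonomous unpublished manuscript}

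\begin{document}

\begin{abstract}
We show that every complete four-dimensional gradient shrinking Ricci soliton is diffeomorphic to the interior of a compact manifold with boundary. Nothing is assumed at infinity. The result comes from a growth bound: the curvature grows at most like a power of the distance that is strictly less than two. We also show that each end either has quadratic curvature decay away from finitely many directions, or is asymptotically locally isometric to $\Sp^2\times\RR^2$.

The main ingredient is a strong unique continuation theorem for the time at which a neck pinches. It is proven by extending the neck holomorphically along its axis and applying the three circles theorem.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Singularities of Ricci flow are modeled on shrinking solitons. Up to dimension three these are all known, \cite{P}, \cite{Na}, \cite{CCZ}. In dimension four there is no list, and most of what is known about the non-compact ones starts from a bound on the curvature. A blow-up does not come with such a bound.

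Colding and Minicozzi, \cite{CM1}, found that the linear theory needs no hypothesis at infinity. On any shrinker, $L^2$ eigentensors of the drift Laplacian grow polynomially when measured on the level sets of the potential. Their argument has to allow for the possibility that the potential has critical points arbitrarily far out, so that the level sets keep changing topology. The finite topological type conjecture, \cite{FMZ}, predicts that a shrinker cannot acquire infinite topology in this way. We will prove the conjecture in dimension four, the first open case, by bounding the growth of the curvature itself.

\subsection{Results}
A \emph{shrinker} is a complete connected Riemannian manifold $(M,g)$ with a function $f$ such that
\begin{align}\label{e:shrinker}
\Ric+\Hess_f=\tfrac12\, g\,,\qquad S+|\nabla f|^2=f\,,
\end{align}
where $S$ is the scalar curvature. One always has $S\geq 0$, \cite{Ch}, and $2\sqrt f$ differs from the distance to a fixed point by a bounded amount, \cite{CZ}. At a critical point of $f$ we have $S=f$. Thus quadratic growth of the curvature is exactly the rate that has to be beaten.

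\begin{Thm}\label{t:main}
For every four-dimensional shrinker there are $\alpha>0$ and $C$ so that
\begin{align}\label{e:main}
|\Rm|\leq C\,(1+f)^{1-\alpha}\,.
\end{align}
In particular, the critical set of $f$ is compact, $M$ has finitely many ends, and $M$ is diffeomorphic to the interior of a compact manifold with boundary.
\end{Thm}

It follows that $b=2\sqrt f$ has $|\nabla b|\to1$ at infinity, so in dimension four the weight $|\nabla b|$ in the averages of \cite{CM1} is asymptotically one.

The second theorem describes the ends. A point of $M$ where $f$ is large can be viewed as a point of the associated Ricci flow at time $-1/f$. A sequence going to infinity converges to a \emph{direction} if the conjugate heat kernels based at these points converge; see Section \ref{s:flow}. On a conical end, the directions are the points of the link. A direction is \emph{singular} if $f\,|\Rm|$ is unbounded along some sequence converging to it, that is, if quadratic curvature decay fails there.

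\begin{Thm}\label{t:ends}
On each end of a four-dimensional shrinker, at least one of the following holds:
\begin{enumerate}
\item There are only finitely many singular directions.
\item $S\to1$ at infinity and every pointed limit along the end is a quotient of $\Sp^2\times\RR^2$.
\end{enumerate}
\end{Thm}

The constants in Theorem \ref{t:main} depend on the shrinker. We do not prove that the curvature is bounded. The proof leaves room for finitely many directions in which the level sets of $f$ behave like the degenerate neckpinches of \cite{AIK}.

Here is the idea. Far out, the level sets of $f$ evolve roughly by three-dimensional Ricci flow, with infinity as the final time. The danger is that infinitely many pieces pinch off as this time is approached. Spherical pieces are easy to understand, so the issue is a direction modeled on $\Sp^2\times\RR^2$. There each two-sphere has a predicted pinching time, which is a function on $\RR^2$. If this function vanishes to finite order, then the self-similarity forces its leading term to be a power of a linear function, and this leaves no room for further pinching nearby. If it vanishes to infinite order, then we show that it vanishes identically. The function is not known to be analytic. However, at each scale it agrees to very high accuracy with a holomorphic function, and this is enough to carry a frequency bound from one scale to the next.

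\vskip1mm
Finite topological type was proven by Fang, Man and Zhang, \cite{FMZ}, when $S$ is bounded. In dimension four, Munteanu and Wang showed that a bound on $S$ gives a bound on $\Rm$, and they studied the ends under this assumption, \cite{MW2}, \cite{MW3}; see \cite{CRZ} for estimates under a growth condition on $S$. Chow, Freedman, Shin and Zhang, \cite{CFSZ}, obtained the borderline quadratic bound for four-dimensional shrinkers that arise as singularity models. Li and Wang, \cite{LW3}, proved that K\"ahler shrinker surfaces have bounded curvature. Recent results under hypotheses on the scalar curvature or the entropy include \cite{BB}, \cite{OW} and \cite{LOQW}. That limits at infinity split off a line goes back to \cite{Na}; cf. \cite{MW3}, \cite{BB}. We rely on Bamler's compactness theory, \cite{B1}--\cite{B3}, as extended to shrinkers in \cite{LW1}, \cite{LW2}.

Rigidity and uniqueness of cylindrical blow-ups are studied in \cite{CM2}, \cite{FL}, \cite{BL}; we do not use these results. Unique continuation from an entire cylindrical end is due to Kotschwar and Wang, \cite{KW}. Our statement is local and concerns only the pinching time. The examples for mean curvature flow in \cite{HZ} and \cite{T} suggest that the flow itself has no local unique continuation and that analyticity has to enter. We borrow three classical devices: the parameter trick for analyticity, \cite{A}, the Lyapunov--Perron construction of stable manifolds, and finite iteration with Cauchy estimates, as in \cite{Ne}.

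\section{The flow of a shrinker and its blow-ups}\label{s:flow}

From now on $M$ is a non-compact four-dimensional shrinker, and constants may depend on it. Its fundamental group is finite, \cite{Wy}, and heat kernels push forward under finite coverings. We may therefore assume that $M$ is simply connected.

Let $\phi_t$, $t<0$, be the flow of $\nabla f/|t|$ with $\phi_{-1}=\mathrm{id}$. Then $g_t=|t|\,\phi_t^*g$ is a Ricci flow. With respect to $g_t$, the function $F=|t|\,f\circ\phi_t$ satisfies
\begin{gather}
\partial_tF=-|t|\,S\,,\qquad |\nabla F|^2+t^2S=F\,,\qquad \Hess_F=\tfrac12\,g_t-|t|\Ric\,,\label{e:F}\\
(\partial_t-\Delta)F=-2\,,\qquad \langle\nabla F,\nabla S\rangle=|t|\,(\Delta S+2|\Ric|^2)-S\,.\label{e:FS}
\end{gather}
Let $Y=\{F=1\}\subset M\times(-\infty,0)$. A point $y=(x_y,t_y)\in Y$ corresponds to the point $\bar y=\phi_{t_y}(x_y)$ of the shrinker. Every point with $f>0$ arises once in this way, and
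\[
f(\bar y)=|t_y|^{-1}\,,\qquad |\Rm|(y)=(f\,|\Rm|)(\bar y)\,.
\]

Let $\nu_{y;t}$, $t<t_y$, be the conjugate heat kernel measures based at $y$, and let $\cN_y(\tau)$ be the pointed Nash entropy, where $\tau=t_y-t$. We will use four known facts. For compact flows they are in \cite{P}, \cite{B1}--\cite{B3}. They hold for the flow of a shrinker, without curvature assumptions, by \cite{LW1}, \cite{LW2}.
\begin{itemize}
\item[(A)] Each $\nu_{y;t}$ is a probability measure with density at most $C_0\tau^{-2}$, and $\iint d_t^2\,d\nu_{y;t}\,d\nu_{y;t}\leq C_0\tau$. The $W_1$-Wasserstein distance between $\nu_{y;t}$ and $\nu_{y';t}$ is non-decreasing in $t$.
\item[(B)] $\cN_y(\tau)\in[-C_0,0]$ is non-increasing in $\tau$. If $\cN_y(\tau)\geq-1/C_0$, then $|\Rm|(y)\leq C_0/\tau$.
\item[(C)] Suppose that $\cN_{y_i}(\lambda r_i^2)\to W$ for every $\lambda>0$. Then a subsequence of the flows, rescaled by $r_i^{-1}$ about $y_i$, converges to the flow of a complete shrinker orbifold with isolated singularities, entropy $W$ and final time zero. The convergence is smooth on the regular part, and the measures converge smoothly to the Gaussian probability measure of the limit.
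\item[(D)] If $|\Rm|\leq r^{-2}$ on $B_t(x,r)$, then $|\Rm|(x,t')\leq C_0r^{-2}$ for all negative $t'\in[t,t+r^2/C_0]$.
\end{itemize}
Here (D) combines pseudolocality with non-collapsing.

If $\psi$ is constant near infinity, then \eqref{e:FS} gives $\frac{d}{d\tau}\int\psi(F)\,d\nu=\int(2\psi'+\psi''|\nabla F|^2)\,d\nu$. Apply this to truncations of $F$ and $(F-1)^2$ that do not increase $\psi'$ or $\psi''$. For $y\in Y$ we get
\begin{align}\label{e:moments}
\int F\,d\nu_{y;t}\leq1+2\tau\,,\qquad\text{and}\qquad\int(F-1)^2\,d\nu_{y;t}\leq12\,\tau\quad\text{if }\tau\leq1\,.
\end{align}
Suppose that $y_i\in Y$ and $t_{y_i}\to0$. By (A), parabolic estimates and \eqref{e:moments}, a subsequence of the $\nu_{y_i;t}$ converges locally smoothly, and in total variation, to a family of probability measures $\nu_{X;t}$, $t<0$. Such a limit is a \emph{direction} $X$, and we write $y_i\to X$ and $t_X=0$. It is \emph{singular} if $|\Rm|(y_i)\to\infty$ for some $y_i\to X$. The directions form a compact metrizable space in which the singular ones are closed.

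A \emph{base point} is a point of $Y$ or a direction. Both (A) and \eqref{e:moments} hold for all base points. A \emph{center} of $y$ at time $t$ is a point $z$ with $\int d_t^2(z,\cdot)\,d\nu_{y;t}\leq C_0\tau$. Centers exist by (A), and $x_y$ is the center at time $t_y$. Since $|\nabla\sqrt F|\leq\frac12$, \eqref{e:moments} gives
\begin{align}\label{e:center}
F=1+O(\sqrt\tau)\quad\text{at every center.}
\end{align}
The first lemma follows centers forward in time.

\begin{Lem}\label{l:track}
Given $K$, there is $L$ with the following property. Let $t_0<t_1\leq t_y\leq t_0+\tau$ with $t_1<0$, and let $z$ be a center of $y$ at time $t_0$. If $|\Rm|\leq K/\tau$ on $B\times[t_0,t_1]$, where $B=B_{t_0}(z,L\sqrt\tau)$, then $B$ contains every center of $y$ at time $t_1$.
\end{Lem}

\begin{proof}
The metrics $g_t$ are uniformly equivalent on $B$. By Shi's estimates, their connections differ by at most $C(K)/\sqrt\tau$ on $\frac12B$. Smoothing the distance function gives a cutoff $\chi$, equal to one on $\frac14B$ and supported in $\frac12B$, with $|\Delta_{g_t}\chi|\leq C(K)/(L\tau)$. Since $\frac{d}{dt}\int\chi\,d\nu=-\int\Delta\chi\,d\nu$, we get $\nu_{y;t_1}(\frac12B)\geq\frac12$ for large $L$. Every center at time $t_1$ is then within $g_{t_1}$-distance $\sqrt{2C_0\tau}$ of $\frac12B$.
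\end{proof}

\begin{Lem}\label{l:split}
In (C), suppose that $y_i\in Y$, $r_i\to0$ and $t_{y_i}/r_i\to0$. Then the limit is a smooth product $\RR\times N$, and $(F-1)/r_i$ subconverges to a coordinate on $\RR$. The possibilities for $N$ are
\[
\RR^3\,,\qquad \Sp^3/\Gamma\,,\qquad\Sp^2\times\RR\,,\qquad(\Sp^2\times\RR)/\ZZ_2\,,
\]
with $e^W$ equal to $1$, $2\sqrt\pi\,e^{-3/2}/|\Gamma|$, $2/e$ and $1/e$, respectively. The group $\ZZ_2$ acts by the antipodal map times a reflection.
\end{Lem}

\begin{proof}
Work on a compact subset of the regular part, where $|t|=o(r_i)$. The functions $(F-1)/r_i$ are bounded by \eqref{e:moments} and the gradient bound for $\sqrt F$. By \eqref{e:F}, in the rescaled flows the lengths of their gradients tend to one, while their Hessians and time derivatives tend to zero. The limit function thus has a parallel unit gradient. At a singular point this would give a non-zero vector fixed by a non-trivial group acting freely on $\Sp^3$. Hence the limit is smooth and splits. The factor $N$ is an orientable three-dimensional shrinker, and these are classified in \cite{CCZ}. The values of $e^W$ are the Gaussian densities.
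\end{proof}

As the limit is smooth and complete, the convergence is in the pointed Cheeger--Gromov sense at centers.

\begin{Cor}\label{c:tangent}
If $X$ is singular, then there is $W<0$ so that every sequence of blow-ups about time zero and the centers of $X$ subconverges to a limit as in Lemma \ref{l:split} with entropy $W$.
\end{Cor}

\begin{proof}
Take $y_i\to X$ with $|\Rm|(y_i)\to\infty$, so that the monotone functions $\cN_{y_i}$ converge pointwise. Let $W$ be the limit of the limiting function as $\tau\to0$. It is negative by (B). Given $r_j\to0$, apply Lemma \ref{l:split} to $y_{i(j)}$ and $r_j$, where $i(j)\to\infty$ sufficiently fast.
\end{proof}

We call $X$ \emph{spherical} if $N=\Sp^3/\Gamma$ and \emph{cylindrical} otherwise. The value of $W$ decides which. Finally, we record that long necks persist.

\begin{Lem}\label{l:persist}
Suppose that time slices of rescalings of the flow, pulled back by immersions of sets exhausting $\Sp^2\times\RR^2$, converge in $C^{10}_{\rm loc}$ to a round cylinder. Then the pulled back flows converge in $C^7_{\rm loc}$ to the shrinking cylinder at later times, as long as they are defined and stay a definite time away from its extinction.
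\end{Lem}

\begin{proof}
For a short time, (D) and Shi's local estimates with bounds on the initial derivatives give a limit flow. It is complete and has bounded curvature, so it is the shrinking cylinder, \cite{ChZ}. This improves the curvature bound to that of the cylinder, and the argument can be repeated.
\end{proof}

\section{Spherical level sets of $f$}

A \emph{finger} is a compact domain $D$ in the shrinker such that $\max_Df\leq2\min_Df$, the boundary $\partial D$ is a connected component of a level set of $f$, and $\nabla f$ is non-zero and points into $D$ along $\partial D$. A finger is forward invariant under the flow of $\nabla f$. It contains a critical point of $f$, namely a maximum. The main result of this section disposes of the limits $\RR\times\Sp^3/\Gamma$.

\begin{Pro}\label{p:spherical}
\begin{enumerate}
\item If $N=\Sp^3/\Gamma$ in Lemma \ref{l:split} and $r_i^2/t_{y_i}\to0$, then $\bar y_i$ lies in a finger for large $i$.
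\item A spherical direction $X$ is isolated among all directions, and $|\Rm|(\bar y_i)$ is bounded whenever $y_i\to X$.
\end{enumerate}
\end{Pro}

We need two lemmas. The first is a version of the weighted mean curvature comparison; cf. \cite{WW}, \cite{MW1}.

\begin{Lem}\label{l:trapped}
Let $\Sigma$ be a component of $\{f=c\}$ on which $\nabla f\neq0$, and set $\nn=\nabla f/|\nabla f|$. If $S-2\Ric(\nn,\nn)\geq103$ on $\Sigma$, then $\Sigma$ bounds a finger.
\end{Lem}

\begin{proof}
Along a geodesic leaving $\Sigma$ in the direction $\nn$, let $H$ be the mean curvature of the parallel hypersurfaces and set $G=H-f'+\sqrt f$. By \eqref{e:shrinker}, we have $H\leq G$ and
\[
G'\leq-\tfrac13H^2-\tfrac12+(\sqrt f)'\leq-\tfrac13H^2\,.
\]
On $\Sigma$, we have $|\nabla f|\,H=\frac32-S+\Ric(\nn,\nn)$ and $|\nabla f|\,(\sqrt f-|\nabla f|)\leq S/2$. Thus $G\leq-50/\sqrt c$ initially. It follows that $G'\leq-G^2/3$, so there is a focal point within distance $3\sqrt c/50$. Since $M$ is simply connected, $\Sigma$ separates. The side into which $\nn$ points lies within this distance of $\Sigma$. It is a finger because $|\nabla\sqrt f|\leq\frac12$.
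\end{proof}

\begin{Lem}\label{l:locate}
Let $y\in Y$ and $t=t_y-\tau$ with $0<\tau\leq1$. Let $D$ be an open set with $F(\cdot,t)=1-\kappa$ on $\partial D$, where $\kappa\geq4\sqrt\tau$. If $\nu_{y;t}(D)\geq\frac9{10}$, then $x_y\in D$.
\end{Lem}

\begin{proof}
Let $h$ be zero on $D$ and $(F-1+\kappa)_+$ off $D$. Since $\partial_tF\leq0$, the function $h$ is continuous on $M\times[t,t_y]$, and by \eqref{e:FS} it is a subsolution of the heat equation. Cutting off with a function of $F/R$ produces bounded errors supported in $\{F\geq R\}$, and these disappear as $R\to\infty$ by \eqref{e:moments}. If $x_y\notin D$, then we get the contradiction
\[
\kappa=h(y)\leq\int h\,d\nu_{y;t}\leq10^{-1/2}\,(\kappa+\sqrt{12\,\tau})<\kappa\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:spherical}]
For (1), let $t=t_{y_i}-r_i^2$. Choose $K\geq4$ so that $(-\infty,-K]\times N$ has Gaussian measure less than $\frac1{20}$. A regular component $\Sigma_i$ of $\{F(\cdot,t)=1-Kr_i\}$ converges to $\{-K\}\times N$. On $\phi_t(\Sigma_i)$, the metric $g$ has
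\[
S-2\Ric(\nn,\nn)=(\tfrac32+o(1))\,|t|/r_i^2\to\infty\,.
\]
Hence $\phi_t(\Sigma_i)$ bounds a finger. The finger contains $\phi_t(x_{y_i})$ by Lemma \ref{l:locate}, and thus contains $\bar y_i$ by forward invariance.

For (2), Corollary \ref{c:tangent} gives for each $t$ close to zero a regular component $\Sigma_t$ of $\{F(\cdot,t)=1\}$ within distance $C\sqrt{|t|}$ of the centers of $X$. It depends continuously on $t$ and has $|\Rm|\leq C/|t|$. The hypersurfaces $\phi_t(\Sigma_t)$ sweep out a component $T$ of a superlevel set of $f$, and the curvature of $g$ is bounded on $T$. Fix $K$ large and then $t$ close to zero, so that
\[
D=\phi_t^{-1}(T)\cap\{F(\cdot,t)>1-K\sqrt{|t|}\}
\]
has $\nu_{X;t}(D)>\frac{19}{20}$. Lemma \ref{l:locate} and forward invariance give $\bar y\in T$ whenever $\nu_{y;t}$ is close to $\nu_{X;t}$. If $\bar y\in T$, then $x_y$ is within $C\sqrt{|t_y|}$ of a center of $X$. By the monotonicity in (A), the only direction of $T$ is $X$.
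\end{proof}

The next lemma shows that fingers alone cannot produce infinite topology.

\begin{Lem}\label{l:tree}
If every critical point of $f$ outside a compact set lies in a finger, then the critical set is compact.
\end{Lem}

\begin{proof}
Let $c$ be a large regular value and let $K$ be a component of $\{f\leq c\}$ containing a minimum of $f$. Flow each of the finitely many components of $\partial K$ by $\nabla f/|\nabla f|^2$ for as long as possible. It sweeps out a tube $T$ of components of level sets. Either $T$ is closed and $f\to\infty$ along it, or its closure contains a critical point.

In the second case, this point is interior to a finger $D$, and $D$ contains no minimum of $f$. The connected set $K\cup T$ meets both $D$ and its complement, so it meets $\partial D$. It is a union of components of level sets, so it contains $\partial D$. If $\partial D\subset T$, then the part of $T$ beyond $\partial D$ lies in $D$. Otherwise all of $T$ lies in $D$.

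Consequently, the union of $K$, the tubes and these finitely many fingers is open and closed. It is therefore $M$, and the tubes contain no critical points.
\end{proof}

\section{Necks and their holomorphic extensions}\label{s:necks}

Let $\cB$ be the complexified space of $C^{10,1/2}$ sections of $\mathrm{Sym}^2(T^*\Sp^2\oplus\RR^2)$ over $\Sp^2$. A metric $h$ on $\Sp^2\times O$, $O\subset\RR^2$, and a scale $\tau>0$ determine a map $O\to\cB$. Its value at $s$ is the tensor $h/\tau$ along $\Sp^2\times\{s\}$, written in the coordinates $s/\sqrt\tau$.

For small $a\in\CC$ and $p=(q,Q)\in\CC^3\times\mathrm{Sym}^2\CC^2$, define an element of $\cB$ by
\[
\cC(a,p)=2\,(1+a)\,\big(\sqrt{1+q\cdot q}+q\cdot\theta\big)^{-2}g_{\Sp^2}+\langle(\mathrm{Id}+Q)\,ds,ds\rangle\,,\qquad\theta\in\Sp^2\,.
\]
For real parameters this is a round cylinder, pulled back by a conformal map of $\Sp^2$ and a linear map of $\RR^2$. Let $\cV$ be the $L^2$ orthogonal complement of the seven-dimensional image of $d\cC(0)$. Each element of a fixed small neighborhood of $\cC(0)$ is uniquely $\cC(a,p)+v$ with $v\in\cV$. We call $u=(a,p,v)$ its \emph{state} and set $\|u\|=|a|+|p|+\|v\|$.

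We will fix, in this order, a large constant $E$, small constants $c_0$ and $\eps$, and a large constant $L$. Set
\[
\Omega=\{s\in\CC^2:\ |\mathrm{Re}\,s|+c_0^{-1}|\mathrm{Im}\,s|<1\}\,.
\]
This is a convex set between the balls of radii $c_0/2$ and $1$.

A \emph{neck} at a base point $y$, with \emph{scale} $\tau$ and \emph{radius} $\rho$, is a smooth immersion $\iota:\Sp^2\times\{|s|<\rho\}\to M$ with two properties at the time $t=t_y-\tau$:
\begin{itemize}
\item $\iota(\Sp^2\times\{0\})$ contains a center of $y$.
\item The state $u(s)$ of $\iota^*g_t$ at scale $\tau$ is defined and extends holomorphically to $\rho\,\Omega$.
\end{itemize}
Bounds on $u$ refer to all of $\rho\,\Omega$. We write $\Lambda=\rho/\sqrt\tau$. The sphere over $s$ is predicted to pinch at about the time $t_y+\tau a(s)$. By the Cauchy estimates,
\begin{align}\label{e:Sa}
|\tau S-(1+a)^{-1}|\leq C\,(\|v\|+\Lambda^{-1})\qquad\text{for real }|s|\leq\rho/2\,,
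\end{align}
provided that $\Lambda\geq1$.

To \emph{normalize} a neck, we compose $\iota$ with the inverses of the conformal and linear maps given by $p(0)$. These maps preserve the family $\cC$, since the conformal group acts linearly on $(\sqrt{1+q\cdot q},q)$. The variable $s$ and the radius change by a factor $1+O(|p(0)|)$. At corresponding points, the new state is within $C_1\|v\|$ of $(a,p',0)$. Here $C_1\geq1$ is universal, and $p'$ is a smooth function of $p$ and $p(0)$ that vanishes if $p=p(0)$ and equals $p$ if $p(0)=0$.

\subsection{One step of the flow}
Consider the Ricci--DeTurck flow relative to the connection of the cylinder, for $-1\leq t\leq-1/E$. It has the solution $\bar U=-2t\,g_{\Sp^2}+|ds|^2$. Its coefficients do not depend on $s$, and it is rational in the metric and its derivatives. Write it as
\begin{align}\label{e:RD}
\partial_tU=\mathcal Q(U,J)\,,\qquad J=(\partial_sU,\partial_s^2U)\,,
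\end{align}
where $\mathcal Q$ only differentiates along $\Sp^2$.

Let $\cX$ be the parabolic H\"older space on $\Sp^2\times[-1,-1/E]$ that corresponds to $\cB$. For the moment, regard $J\in\cX^5$ as a given forcing term. By Schauder theory and the implicit function theorem, if $u$ and $J$ are small, then \eqref{e:RD} has a unique solution $\cS(u,J)\in\cX$ near $\bar U$ with initial state $u$. Let $\cT(u,J)$ be its final state at scale $1/E$. Both maps are holomorphic.

The DeTurck vector field of $\cC(a,p)$ vanishes, because conformal maps of surfaces are harmonic. Therefore $\cT((a,p,0),0)=(Ea,p,0)$.

In orthonormal frames and the time $-\log|t|$, the linearization of \eqref{e:RD} with $J=0$ is generated by $\Delta+2\Rm$ on the sphere of radius $\sqrt2$. On multiples of $g_{\Sp^2}$ its eigenvalues are $1-l(l+1)/2$, and on the $\RR^2$ components they are $-l(l+1)/2$, for $l=0,1,\dots$. They are at most $-\frac12$ on the mixed components and at most $-1$ on the trace-free spherical ones. The non-negative eigenspaces thus span the image of $d\cC(0)$. It follows that
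\begin{align}\label{e:T}
\cT(u,J)=(Ea,\,p,\,\cP v)+R(u,J)\,,
\end{align}
where $\cP:\cV\to\cV$ is linear with norm $O(E^{-1/2})$, the remainder $R$ vanishes when $v=0$ and $J=0$, and $d_uR(0,0)=0$. Fix $E\geq10$ so that $\|\cP\|\leq\frac12E^{-1/3}$ and $C_1E^{-1/3}\leq\frac12$. If $\|u\|,\|u'\|\leq4\eps$, then, with $C$ independent of $\eps$,
\begin{align}\label{e:R}
\begin{split}
\|R(u,J)\|&\leq C\eps\|v\|+C\|J\|\,,\\
\|R(u,J)-R(u',J')\|&\leq C\eps\|v-v'\|+C\|J-J'\|\\
&\qquad+C\,(\|v\|+\|v'\|+\|J\|+\|J'\|)\,\|u-u'\|\,.
\end{split}
\end{align}
Set $J_\tau U=(\sqrt\tau\,\partial_sU,\tau\,\partial_s^2U)$. The next proposition advances a neck, and loses only a multiple of $\sqrt\tau$ from its complex domain.

\begin{Pro}\label{p:step}
The constants $c_0$, $\eps$ and $L$ can be chosen as follows. Given a neck with $\|u\|\leq4\eps$ and $\Lambda>2L$, there is a holomorphic map $U$ from $(\rho-L\sqrt\tau)\,\Omega$ to a small ball about $\bar U$ in $\cX$ with
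\[
U=\cS(u,J_\tau U)\,.
\]
For real $s$, it is the rescaled flow in a DeTurck gauge. Moreover, if $u^+=\cT(u,J_\tau U)$, then there is $c\in\RR^2$ with $|c|\leq L\sqrt\tau$ so that $u^+(c+\cdot)$ is the state of a neck at the same base point with scale $\tau/E$ and radius $\rho-2L\sqrt\tau$.
\end{Pro}

\begin{proof}
Scale and translate so that $\tau=1$ and $t_y=0$. We first construct $U$ for real $s$. By the Cauchy estimates and Lemma \ref{l:persist}, if $\eps$ is small and $L_1$ is large, then $\iota^*g_t$ is as close as we wish to $\bar U$ in $C^7$ on $\{|s|\leq\rho-L_1\}\times[-1,-1/E]$. Interpolate between this family and $\bar U$ near the boundary, and solve the harmonic map heat flow from the resulting family on $\Sp^2\times\RR^2$ to the cylinder, starting at the identity. The solution $\psi_t$ stays $C^6$ close to the identity. Hence $U=(\iota\circ\psi_t^{-1})^*g_t$ solves \eqref{e:RD} on $\{|s|\leq\rho-2L_1\}$ and is $C^5$ close to $\bar U$. Its initial value is close in $C^{10,1/2}$. By the Schauder estimates, $U-\bar U$ is as small as we wish in the full parabolic norm on $\{|s|\leq\rho-3L_1\}$.

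To extend $U$, choose a smooth function $\beta$ on $\RR^2$, with universal bounds on its derivatives of positive order, such that
\[
(\rho-5L_1-|x|)_+\leq\beta(x)\leq(\rho-4L_1-|x|)_+\,.
\]
Let $\chi$ be a cutoff supported in $\{|x|<\rho-3L_1\}$ and equal to one near the support of $\beta$. For small $\lambda\in\RR^2$, the map $x\mapsto U(x+\lambda\beta(x))$ solves \eqref{e:RD} with $\partial_s$ replaced by the operator $\partial^\lambda$ given by the chain rule. The coefficients of $\partial^\lambda$ are the entries of $(\mathrm{Id}+\lambda\otimes\nabla\beta)^{-1}$, so the equation makes sense for complex $|\lambda|\leq2c_0$. Write it as $\mathcal D(V-\bar U)=N_\lambda(V)$, where $\mathcal D$ is the linearization of the Ricci--DeTurck flow at $\bar U$. Then $N_\lambda(\bar U)=0$, and the Lipschitz constant of $N_\lambda$ in the Schauder norms is at most $C(c_0+\|V-\bar U\|)$.

Let $\lambda$ range over a convex neighborhood of $\{i\xi:\xi\in\RR^2,\ |\xi|\leq c_0\}$, so thin that $x+\lambda\beta(x)\in(\rho-2L_1)\,\Omega$ on the support of $\chi$. Let $U_0$ be the holomorphic initial value. On all of $\Sp^2\times\RR^2$, solve
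\[
\mathcal DZ=\chi\,\big(N_\lambda(U+Z)-N_0(U)\big)\,,\qquad Z|_{t=-1}=U_0(x+\lambda\beta(x))-U_0(x)\,.
\]
If $c_0$ and then $\eps$ are small, the contraction principle gives a unique small solution $Z_\lambda$. It is holomorphic in $\lambda$, and the bounds do not depend on $\rho$. Set $V_\lambda=U+Z_\lambda$. For small real $\lambda$, uniqueness gives $V_\lambda(x)=U(x+\lambda\beta(x))$, and thus $\partial_\lambda V_\lambda=\beta\,\partial^\lambda V_\lambda$. By holomorphy this identity holds for all $\lambda$. It says that $dV_\lambda(x)$ is a combination of the components of $d(x+\lambda\beta(x))$. In other words,
\[
U(x+i\xi\beta(x)):=V_{i\xi}(x)
\]
satisfies the Cauchy--Riemann equations. This defines $U$ on $(\rho-5L_1)\,\Omega$. It is bounded in $\cX$ and pointwise holomorphic, so it is holomorphic into $\cX$.

The extension solves \eqref{e:RD} by the identity theorem. For large $L$, the Cauchy estimates make $J_1U$ small on $(\rho-L)\,\Omega$, and there $U=\cS(u,J_1U)$ by uniqueness. Lemma \ref{l:track} gives the new center.
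\end{proof}

A \emph{step} is the passage to this new neck, followed by any decrease of the radius. By \eqref{e:T}, \eqref{e:R} and the Cauchy estimates, on $(\rho-d)\,\Omega$ with $d\geq2L\sqrt\tau$ we have
\begin{align}\label{e:step}
\begin{split}
|a^+-Ea|+|p^+-p|&\leq C\,(\|v\|+\sqrt\tau/d)\,,\\
\|v^+\|&\leq E^{-1/3}\|v\|+C\sqrt\tau/d\,.
\end{split}
\end{align}

\subsection{Limits of necks}
A sequence of necks with $\|u\|\leq4\eps$ is \emph{fine} if $\tau\to0$, $\Lambda\to\infty$, $\sup\|v\|\to0$, and $(a,p)(\rho z)$ converges locally uniformly on $\Omega$. The limit $(A,B)$ is the \emph{profile}. It is holomorphic, and real for real $z$. The convergence can always be arranged by Montel's theorem. By \eqref{e:step}, a step that multiplies the radius by $\lambda<1$ changes the profile by
\begin{align}\label{e:profile}
(A,B)\mapsto\big(EA(\lambda\,\cdot),\,B(\lambda\,\cdot)\big)\,,
\end{align}
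and the convergence is then uniform on $\Omega$.

\begin{Lem}\label{l:exist}
At a cylindrical direction there is a fine sequence with $\sup\|u\|\to0$.
\end{Lem}

\begin{proof}
By Corollary \ref{c:tangent}, the blow-ups, pulled back by immersions and put in DeTurck gauge, converge smoothly to $\bar U$. Fix a large radius and repeat the extension argument with $x+\lambda\zeta(t)\beta(x)$, where $\zeta$ increases from $\zeta(-1)=0$ to $\zeta(-1/E)=1$. Now $Z$ starts at zero, so the initial value need not be holomorphic. The equation gains a linear first order term. This does not affect the solvability of the linearized problem, although the bounds now depend on the radius. Since $U\to\bar U$, the implicit function theorem gives solutions $Z_\lambda\to0$, holomorphic in $\lambda$. At the final time this gives necks with $\Lambda$ as large as we like and $u\to0$. Take a diagonal sequence.
\end{proof}

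\begin{Lem}\label{l:zoom}
Suppose that the profile $A$ of a fine sequence vanishes to order exactly $k\geq1$ at zero. Then there is a fine sequence at the same base points with $u(\rho z)\to(P,0,0)$ in $C^1(\Omega)$, where $P\neq0$ is a real homogeneous polynomial of degree $k$ and $\sup_\Omega|P|\leq\eps$. It is obtained by normalizing, decreasing the radius by fixed factors, and taking steps that multiply the radius by $E^{-1/k}$. The number of steps may be any sequence that tends to infinity slowly enough.
\end{Lem}

\begin{proof}
Normalize and decrease the radius so that $B(0)=0$, $|B|\leq\eps$ and $|A(z)|\leq\eps|z|^k$. After $l$ steps the profile is $(E^lA(E^{-l/k}z),B(E^{-l/k}z))$, by \eqref{e:profile}. It satisfies the same bounds and converges to the leading term of $A$ and zero as $l\to\infty$. Take a diagonal sequence and halve the radius.
\end{proof}

The next lemma is where the self-similarity of the flow enters the analysis of necks.

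\begin{Lem}\label{l:symmetry}
Consider a fine sequence with $B=0$ and $\rho\,|t|/\tau\to0$, where $t$ is the time of the neck. Along a subsequence, $\nabla F$ at the center converges to a unit vector $e\in\RR^2$, and the following hold for real $z=s/\rho$ with $|z|<\frac12$:
\begin{enumerate}
\item Geodesics starting at $|s|=O(\sqrt\tau)$, whose initial velocities converge to a unit vector $\xi\in\RR^2$, project in the limit to the unit speed ray in the direction $\xi$.
\item $(F-1)/\rho\to\langle e,z\rangle$.
\item $\partial_eA=0$.
\end{enumerate}
\end{Lem}

\begin{proof}
For a unit speed geodesic $\gamma$, let $\mu\in\RR^2$ have components $\langle\gamma',\partial_{s_j}\rangle$. Then $s'=\mu+o(1)$ and $\mu'=\frac12(\partial_sg)(\gamma',\gamma')$. By the Cauchy estimates, $\rho\,\partial_sg$ is a bounded multiple of the spherical part of $g$, up to $o(1)$. Hence $\rho\,|\mu'|\leq C\,|1-|\mu|^2|+o(1)$, and Gronwall's inequality gives (1).

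Since $|t|\geq\tau$, we have $\rho\to0$. By \eqref{e:F} and \eqref{e:center}, we have $|\nabla F|\to1$ and $|\Hess_F|\leq C|t|/\tau=o(1/\rho)$. On the scale $\sqrt\tau$, the field $\nabla F$ thus subconverges to a parallel unit field on $\Sp^2\times\RR^2$, that is, to a vector $e\in\RR^2$. Integrating along the geodesics in (1) gives (2).

By (2) and $|\nabla F|\to1$, the integral curves of $\nabla F$ project in the limit to lines parallel to $e$. By \eqref{e:FS}, the derivative of $\tau S$ along them is $O(|t|/\tau)=o(1/\rho)$. Now (3) follows from \eqref{e:Sa}.
\end{proof}

Let $X$ be a cylindrical direction. By Corollary \ref{c:tangent} and \eqref{e:Sa}, every fine sequence at $X$ has $A(0)=0$. The \emph{order} of $X$ is the least order of vanishing at zero among all of these profiles $A$. It is infinite if every $A$ vanishes identically.

\section{Directions of finite order}

In this section $X$ is a cylindrical direction of order $k<\infty$. The main result is:

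\begin{Pro}\label{p:finite}
If $y_i\to X$ and $|\Rm|(y_i)\geq|t_{y_i}|^{-2+o(1)}$, then infinitely many $\bar y_i$ lie in fingers.
\end{Pro}

We first show that the leading term of the profile is visible on every scale.

\begin{Lem}\label{l:allscales}
There are necks at $X$ with scales $\tau_j=E^{-j}\tau_0$ and radii $\rho_j$, each obtained from the previous one by a step and a normalization, so that
\begin{align}\label{e:ratio}
E^{-2}\leq\rho_{j+1}/\rho_j\leq E^{-1/(2k)}\,.
\end{align}
Every subsequence has a fine subsequence. Its profile has $B=0$ and $A=b\,\langle e^\perp,z\rangle^k$, where $b\neq0$ and $e$ is as in Lemma \ref{l:symmetry}.
\end{Lem}

\begin{proof}
Apply Lemma \ref{l:zoom} to a fine sequence that realizes the order, and set $\eps'=\sup_\Omega|P|$. Fix $\eta>0$, small depending on $k$ and $\eps'$. Call a neck \emph{admissible} if $\Lambda\geq1/\eta$ and $u(\rho z)$ is within $\eta$ of $(P',0,0)$ on $\Omega$, for some real homogeneous $P'$ of degree $k$ with $\sup_\Omega|P'|=\eps'$.

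Admissible necks with $\tau\to0$ have $\Lambda\to\infty$. Otherwise, along a subsequence, $\tau S\to1$ on $\{|s|\leq\rho/2\}$ by Corollary \ref{c:tangent}, and this contradicts \eqref{e:Sa} for small $\eta$.

Given an admissible neck, take a step, normalize, and choose the new radius $\rho^+$ so that the degree $k$ Taylor term of the new $a(\rho^+z)$ has supremum $\eps'$ on $\Omega$. By \eqref{e:step}, the ratio $\rho^+/\rho$ is close to $E^{-1/k}$, so \eqref{e:ratio} holds. The new state has norm at most $4\eps$, and the new $v$ and $p(0)$ are bounded by $\frac12\sup\|v\|+C/\Lambda$. Starting from the $m$-th neck of our fine sequence, repeat this operation for as long as the neck is admissible.

Suppose that for infinitely many $m$ the process stops, after $j_m$ operations. As $m\to\infty$, we have $\Lambda\to\infty$, $v\to0$ and $p(0)\to0$, uniformly over all the necks produced. Pass to a subsequence so that the necks with index $j_m-l$ have a profile $(A_l,B_l)$, for every $l$ for which this makes sense. In the limit the normalizations are trivial and the ratios of the radii are $E^{-1/k}$. Thus
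\[
A_0(z)=E^lA_l(E^{-l/k}z)\,,\qquad B_0(z)=B_l(E^{-l/k}z)\,,\qquad B_l(0)=0\,.
\]
If $j_m$ is bounded, then $(A_0,B_0)=(P,0)$. If $j_m\to\infty$, then letting $l\to\infty$ shows that $B_0=0$ and that $A_0$ has no Taylor terms of degree greater than $k$. It has none of lower degree by the definition of $k$. In both cases $A_0$ is homogeneous of degree $k$ with supremum $\eps'$. The convergence is uniform on $\Omega$, so the last neck was admissible after all.

This contradiction shows that the process continues forever for some $m$. The same limiting argument, applied along this process, shows that each profile has $B=0$ and a non-zero homogeneous $A$ of degree $k$. Since $|t|=\tau_j$ and $\rho_j\to0$, Lemma \ref{l:symmetry} gives the form of $A$.
\end{proof}

Let $z_j$ be a center of $X$ on the central sphere of the $j$-th neck, and set $\kappa=1/(20E^2)$. We may assume that all $\Lambda_j$ are large. For $y\in Y$ with $t_y>-\tau_0$, let $j(y)$ be the first index $j$ such that either $t_y\leq-\tau_{j+1}$, or some center of $y$ at time $-\tau_j$ is farther than $\kappa\rho_j$ from $z_j$. Note that $|t_y|<\tau_{j(y)}$. If $y_i\to X$, then $j(y_i)\to\infty$, because for fixed $j$ the centers of $y_i$ are eventually within $C\sqrt{\tau_j}$ of $z_j$.

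\begin{Lem}\label{l:exit}
Let $y_i\to X$ and write $j=j(y_i)$. If $\tau_j\,|\Rm|(y_i)\to\infty$, then, along a subsequence:
\begin{enumerate}
\item $t_{y_i}/\tau_j$ has a negative limit.
\item There is a fine sequence at the $y_i$, at the times $-\tau_j$, with scales and radii comparable to $\tau_j$ and $\rho_j$. Its profile has $B=0$, $A(0)=0$ and $\nabla A(0)\neq0$.
\end{enumerate}
\end{Lem}

\begin{proof}
If all centers of $y_i$ at time $-\tau_j$ were within $\kappa\rho_j$ of $z_j$, then we would have $t_{y_i}\leq-\tau_{j+1}$. Proposition \ref{p:step} and Lemma \ref{l:track} would then bound $\tau_j|\Rm|(y_i)$. Hence some center is farther than $\kappa\rho_j$ from $z_j$. Applying Lemma \ref{l:track} to the previous step, and using \eqref{e:ratio}, we see that its distance is at most $\rho_j/4$. It therefore lies on the sphere over a point $s_i$ with $\kappa\rho_j/2\leq|s_i|\leq\rho_j/3$.

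Pass to a subsequence so that the $j$-th necks have a profile $A_*=b\,\langle e^\perp,z\rangle^k$, and so that $s_i/\rho_j\to z_*\neq0$ and $t_{y_i}/\tau_j\to T\in[-1,0]$. By \eqref{e:center} and Lemma \ref{l:symmetry}, we have $\langle e,z_*\rangle=0$. Consequently, both $A_*(z_*)$ and $\nabla A_*(z_*)$ are non-zero.

By Lemma \ref{l:persist}, the pulled back flows near $s_i$, rescaled by $\tau_j^{-1/2}$, converge to a cylinder that becomes extinct at time $A_*(z_*)$. If $T<A_*(z_*)$, then Lemma \ref{l:track} again bounds $\tau_j|\Rm|(y_i)$. If $T>A_*(z_*)$, then follow the center to the rescaled time $A_*(z_*)-\delta$. The rescaled ball of radius $\sqrt{2C_0}$ about it has measure at least $\frac12$ and volume $O(\delta)$. The density is bounded independently of $\delta$ by (A), so this is impossible for small $\delta$. Thus $T=A_*(z_*)\neq0$, which gives (1).

For (2), center the $j$-th neck at $s_i$ and regard it as a neck at $y_i$ with scale $\tau_j+t_{y_i}$ and radius $\rho_j/4$. Its profile has $B=0$ and $A(z)=(A_*(z_*+z/4)-T)/(1+T)$.
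\end{proof}

\begin{proof}[Proof of Proposition \ref{p:finite}]
Suppose that no $\bar y_i$ lies in a finger, and write $t_i=t_{y_i}$. We will pass to subsequences freely. We will show that the flow about $y_i$ is cylindrical over a long range of scales, and that the slope from Lemma \ref{l:exit} rules this out.

First we claim that, for every $\delta\in(0,1)$,
\begin{align}\label{e:entropy}
\limsup_{i\to\infty}\ \cN_{y_i}(|t_i|^{2-\delta})\leq\log(2/e)\,.
\end{align}
By (B) and the pigeonhole principle, there are scales $r_i^2\in[|t_i|^{2-\delta/2},|t_i|^{2-\delta}]$ to which Lemma \ref{l:split} applies. The limit is not flat, by (B) and since $r_i^2|\Rm|(y_i)\to\infty$. By Proposition \ref{p:spherical}, we do not have $N=\Sp^3/\Gamma$. Hence $W\leq\log(2/e)$, and \eqref{e:entropy} follows by monotonicity.

Since $\tau_j>|t_i|$, Lemma \ref{l:exit} applies. Lemma \ref{l:zoom}, with order one, then gives a fine sequence at the $y_i$ with
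\[
u(\rho z)\to(\langle\xi,z\rangle,0,0)\ \text{ in }C^1(\Omega)\,,\qquad 0<|\xi|\leq\eps\,.
\]
The ratio $\omega_i=\tau/\rho$ is comparable to $\tau_j/\rho_j$. By \eqref{e:ratio},
\begin{align}\label{e:omega}
\omega_i^2\geq c\,\tau_j^{2-1/k}\geq c\,|t_i|^{2-1/k}\,.
\end{align}
We also have $\rho\,|t|/\tau\leq C\rho_j\to0$. Thus Lemma \ref{l:symmetry} applies, and $\xi$ is orthogonal to $e$.

We may assume that the monotone functions $\lambda\mapsto\cN_{y_i}(\lambda\tau_j)$ converge. If the number of steps in Lemma \ref{l:zoom} grows slowly enough, then $\cN_{y_i}(\lambda\tau)$ has a limit $W$ that does not depend on $\lambda$. The necks converge to a covering of the limit $\RR\times N$ in Lemma \ref{l:split}. Hence $N$ is $\Sp^2\times\RR$ or its $\ZZ_2$ quotient.

Suppose that it is the quotient. The deck transformation acts on $\RR^2$ by a reflection whose linear part fixes $e$. We can then find two lifts of one unit vector on $M$, both at $|s|=O(\sqrt\tau)$, that converge to $e^\perp$ and $-e^\perp$. The corresponding geodesics of length $\rho/4$ have the same image in $M$, so $S$ takes the same value at their endpoints. By Lemma \ref{l:symmetry} and \eqref{e:Sa}, this gives $\langle\xi,e^\perp\rangle=-\langle\xi,e^\perp\rangle$, which is false. Therefore $W=\log(2/e)$.

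Combine this with \eqref{e:entropy} for $\delta=1/(2k)$, with \eqref{e:omega}, and with monotonicity. We see that Lemma \ref{l:split} applies, with $W=\log(2/e)$, to any choice of $r_i^2=\tau'\in[\omega_i^2,\tau]$. Hence, for each $K$ and uniformly for such $\tau'$,
\begin{align}\label{e:round}
\tau'S\to1\quad\text{within distance $K\sqrt{\tau'}$ of the centers of $y_i$ at time $t_i-\tau'$.}
\end{align}

Fix a large $\Lambda_*$. Starting from the $i$-th neck of the fine sequence, take steps that divide the radius by $E$. The ratio $\omega_i$ of scale to radius does not change, and $\Lambda_{l+1}=\Lambda_l/\sqrt E$. We stop when $\Lambda_l\in[\Lambda_*,\sqrt E\,\Lambda_*]$. The scale of the $l$-th neck is $\Lambda_l^2\omega_i^2$, so \eqref{e:round} applies to all of them. Let $A_l(z)$ be the function $a$ of the $l$-th neck, rescaled to $\Omega$. As long as the steps are defined, \eqref{e:step} gives
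\[
\sum_l\big(\sup\|v_l\|+\Lambda_l^{-1}\big)\leq o(1)+C/\Lambda_*\,.
\]
It also gives $A_{l+1}(z)=EA_l(\zeta_l+z/E)$ on $2\Omega$, up to $C(\sup\|v_l\|+\Lambda_l^{-1})$, where $|\zeta_l|\leq L/\Lambda_l$. Differentiate this and sum over $l$. Use \eqref{e:step} for $p_l$, and \eqref{e:Sa} and \eqref{e:round} for $A_l(0)$. We get
\[
\sup_\Omega|\nabla A_l-\xi|+|A_l(0)|+\sup|p_l|+\sup\|v_l\|\leq o(1)+C/\Lambda_*\,.
\]
By induction, $\|u_l\|\leq4\eps$ and all the steps are defined. On the last neck $\Lambda_l$ is bounded, so \eqref{e:Sa} and \eqref{e:round} give $|A_l|\leq o(1)+C/\Lambda_*$ for all real $|z|\leq\frac12$. Hence $|\xi|\leq C/\Lambda_*$. Since $\Lambda_*$ was arbitrary, this contradicts $\xi\neq0$.
\end{proof}

\section{Three circles and directions of infinite order}

In this section $X$ is a cylindrical direction of infinite order, and all necks are at $X$. We will prove the strong unique continuation theorem. It says that a neck of definite size pinches all at once.

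\begin{Thm}\label{t:uc}
There is an infinite sequence of necks with $\|u\|\leq4\eps$ and $\sup\|v\|\to0$, each obtained from the previous one by a step, whose radii are all at least half of the first. The first $\Lambda$ can be taken arbitrarily large.
\end{Thm}

Call a neck \emph{good} if
\[
|a|\leq\eps\,,\qquad|p|\leq\eps-\tau^{1/10}\,,\qquad\|v\|\leq\tau^{1/8}\,.
\]
A \emph{run} is a sequence of steps between good necks in which the step from scale $\tau$ decreases the radius by at least $\tau^{1/4}$. A neck \emph{leads to} $(\tau',\sigma)$ if some run from it ends in a neck with scale $\tau'$ and radius at least $\sigma$. For small $\tau$, \eqref{e:step} shows that such a step preserves the conditions on $p$ and $v$. Only the bound on $a$ can fail.

\begin{Lem}\label{l:slow}
Given $K\geq10$, every good neck with $\rho\geq\tau^{1/10}$ and $\tau$ small, depending on $K$, leads to $(E^{-i}\tau,E^{-i/K}\rho)$ for all $i$. Moreover, there are good necks with $\rho\geq\tau^{1/40}$ and $\tau$ arbitrarily small.
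\end{Lem}

\begin{proof}
Consider a neck with $\|u\|\leq4\eps$, and a step that multiplies its radius by $E^{-1/K}$. If $\tau$, $\Lambda^{-1}$ and $\sup\|v\|$ are small, depending on $K$, then the new neck has $|a|\leq\eps$. Otherwise \eqref{e:profile} would give a fine sequence with $A\not\equiv0$. The first claim follows by induction.

For the second, start with a neck from Lemma \ref{l:exist} and take these steps with $K=50$. Then $\Lambda_i\geq E^{i/3}\Lambda_0$. By \eqref{e:step}, the norm $\|v_i\|$ is at most a small multiple of $E^{-i/4}$, and $p_i$ stays small. The steps therefore continue forever, and for large $i$ the neck is good with $\rho_i\geq\tau_i^{1/40}$.
\end{proof}

The estimate \eqref{e:step} only identifies the pinching time with $\tau a$ up to a power of $\tau$. The next proposition gives a much more accurate holomorphic prediction.

\begin{Pro}\label{p:pinch}
Consider a good neck with $\tau$ small and $\rho\geq\tau^{1/10}$, and set $\ell=|\log\tau|$. There is a holomorphic function $w$ on $(\rho-\tau^{1/5})\,\Omega$ with $|w|\leq\tau$ such that
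\[
m(\sigma)=\sup_{\sigma\Omega}|w|
\]
has the following properties, whenever $\sigma\geq2\tau^{1/5}$ and $\tau_i=E^{-i}\tau$ with $1\leq i\leq\ell^4$:
\begin{enumerate}
\item If $\sigma\leq\rho-\tau^{1/5}$ and $m(\sigma)\leq\eps\tau_i/2$, then the neck leads to $(\tau_i,\sigma-\tau^{1/5})$.
\item If the neck leads to $(\tau_i,\sigma)$, then $m(\sigma-\tau^{1/5})\leq\tau_i$.
\end{enumerate}
\end{Pro}

\begin{proof}
Set $I=\lfloor\ell^4\rfloor$, $J_i=J_{\tau_i}$ and $\eta=e^{-\ell^5}$, and let $(a_0,p_0,v_0)$ be the state of the neck. We will repeatedly use the Cauchy estimate
\begin{align}\label{e:cauchy}
\sup_{(\sigma-\tau^{1/4})\Omega}\|J_iV\|\leq C\,E^{-i/2}\,\tau^{1/4}\,\sup_{\sigma\Omega}\|V\|\,.
\end{align}

We begin by changing $a_0$ to get an approximate solution that pinches uniformly. Set $u_i^0=(0,p_0,\cP^iv_0)$ and $U_i^0=\cS(u_i^0,0)$ for $0\leq i\leq I$. Given $u^n$ and $U^n$, define $u^{n+1}$ and $U^{n+1}$ by
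\begin{align*}
u^{n+1}_{i+1}&=(Ea_i^{n+1},\,p_i^{n+1},\,\cP v_i^{n+1})+R(u_i^n,J_iU_i^n)\,,\\
U_i^{n+1}&=\cS(u_i^{n+1},J_iU_i^n)\,,
\end{align*}
with the boundary conditions $p_0^{n+1}=p_0$, $v_0^{n+1}=v_0$ and $a_I^{n+1}=0$. Thus $p$ and $v$ are solved for forward in $i$, and $a$ backward. At each iteration, decrease the radius by $\tau^{1/4}$.

For sequences of states, use the norm $[u]=\max_i|p_i|+\sum_i(|a_i|+\|v_i\|)$, with suprema taken over the current domain. The solution of the linear recursion with zero boundary conditions is bounded in this norm by $C$ times the sum of the norms of the forcing terms, where $C$ does not depend on $I$. By \eqref{e:R} and \eqref{e:cauchy},
\[
[u^{n+1}-u^0]\leq C\eps\,(\tau^{1/8}+[u^n-u^0])+C\tau^{1/4}\,.
\]
The constant multiplying $\eps$ depends only on $E$, and we take $\eps$ small compared with it. Then $[u^n-u^0]\leq\tau^{1/8}$ for all $n$, and the $U^n$ stay bounded. Set $x_n=[u^{n+1}-u^n]$ and $x_n'=\max_i\|U_i^{n+1}-U_i^n\|$. In the same way,
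\[
x_{n+1}\leq C\,(\eps+\tau^{1/8})\,x_n+C\tau^{1/4}x_n'\,,\qquad x'_{n+1}\leq Cx_{n+1}+C\tau^{1/4}x_n'\,.
\]
Hence $x_n+\tau^{1/8}x_n'$ is at least halved by each iteration. Stop after $\lfloor\ell^6\rfloor$ iterations. This gives holomorphic $\tilde u_i$ and $\tilde U_i$ on $(\rho-\frac12\tau^{1/5})\,\Omega$ with $\tilde p_0=p_0$, $\tilde v_0=v_0$, $|\tilde a_i|+\|\tilde v_i\|\leq2\tau^{1/8}$ and
\[
\|\tilde U_i-\cS(\tilde u_i,J_i\tilde U_i)\|+\|\tilde u_{i+1}-\cT(\tilde u_i,J_i\tilde U_i)\|\leq\eta\,.
\]
Define $w=\tau\,(a_0-\tilde a_0)$ on this domain.

Next we compare with the actual flow. Consider $j\leq I$ steps from the neck, all but possibly the last forming a run. Undo the translations of the centers, which add up to $O(\sqrt\tau)$. The states $u_0,\dots,u_j$ and the maps $U_0,\dots,U_{j-1}$ from Proposition \ref{p:step} are then functions of the original variable $s$. We claim that if they and $w$ are defined on $\sigma'\Omega$, then
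\begin{align}\label{e:compare}
|a_j-w/\tau_j|\leq\tau^{1/10}\,\big(1+m(\sigma')/\tau_j\big)\qquad\text{on }(\sigma'-\tau^{2/9})\,\Omega\,.
\end{align}
Let $n_i$ and $n_i'$ be the suprema of $E^{-i}\|u_i-\tilde u_i\|$ and $E^{-i}\|v_i-\tilde v_i\|$ over $\Omega_i=(\sigma'-i\ell^6\tau^{1/4})\,\Omega$. Then $n_0=m(\sigma')/\tau$ and $n_0'=0$. Pointwise, we have
\[
\|U_i-\tilde U_i\|\leq C\|u_i-\tilde u_i\|+C\|J_i(U_i-\tilde U_i)\|+\eta\,.
\]
Apply this and \eqref{e:cauchy} alternately, $\lceil\ell^5\rceil$ times. Since $U_i-\tilde U_i$ is bounded, we get $\|J_i(U_i-\tilde U_i)\|\leq C\tau^{1/4}(E^in_i+\eta)$ on $\Omega_{i+1}$. Now \eqref{e:T} and \eqref{e:R} give
\[
n'_{i+1}\leq\tfrac12\,n_i'+C\,(\tau^{1/8}n_i+\eta)\,,\qquad n_{i+1}\leq n_i+C\,(n_i'+\tau^{1/8}n_i+\eta)\,.
\]
The last term on the right also bounds the increment of $E^{-i}(a_i-\tilde a_i)$. As $I\tau^{1/8}$ is small, induction gives $n_i\leq2n_0+CI\eta$ and $n_i'\leq C(\tau^{1/8}n_0+\eta)$. Summing the increments,
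\[
|E^{-j}(a_j-\tilde a_j)-w/\tau|\leq CI\,(\tau^{1/8}n_0+\eta)\qquad\text{on }\Omega_j\,.
\]
Multiplying by $E^j$ gives \eqref{e:compare}, since $E^II\eta\leq\tau$ and $I\ell^6\tau^{1/4}\leq\tau^{2/9}$.

For (1), take steps with radii $\sigma-2j\tau^{2/9}$. By induction, \eqref{e:compare} gives $|a_j|\leq\eps/2+2\tau^{1/10}\leq\eps$ on the $j$-th neck for $j\leq i$. The steps thus form a run, and the total loss of radius is less than $\tau^{1/5}$.

For (2), apply \eqref{e:compare} to the given run. For $\sigma'\leq\sigma-\frac12\tau^{1/5}$ we get
\[
m(\sigma'-\tau^{2/9})\leq2\eps\,\tau_i+\tau^{1/10}\,m(\sigma')\,.
\]
Iterate this $I$ times, starting from $m\leq\tau\leq E^I\tau_i$.
\end{proof}

The next lemma makes the infinite order of vanishing quantitative. The point is that a bound for the frequency of $w$ on one scale would persist on all smaller scales.

\begin{Lem}\label{l:frequency}
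If a good neck has $\tau$ small and $\rho\geq\tau^{1/40}$, then
\[
m(2\rho\,e^{-d})\leq\tau\,e^{-\ell^2d}\,,\qquad\text{where }d=\ell/100\,.
\]
\end{Lem}

\begin{proof}
Suppose not. Set $d_k=2^kd$, $\rho_0=\rho$ and $\rho_{k+1}=e^{-d_k}\rho_k$. We will construct good necks with radii $\rho_k$ and scales $\tau_{(k)}=e^{-\ell_k}$, each obtained from the previous one by a run. Their functions $m_k$ from Proposition \ref{p:pinch} will satisfy
\begin{align}\label{e:induct}
\ell_k\geq2^k\ell\,,\qquad m_k(2\rho_{k+1})\geq\tau_{(k)}\,e^{-N_kd_k}\,,\qquad\ell^2\leq N_k\leq2\ell^2\,.
\end{align}
This holds for $k=0$ with $N_0=\ell^2$. Assume it for $k$. Then $\rho_{k+2}\geq\tau_{(k)}^{1/10}$ and $N_kd_{k+2}\leq\ell_k^3$, so all the radii and scales used below are in the range of Proposition \ref{p:pinch}.

Lemma \ref{l:slow}, run until the radius is about $4\rho_{k+1}$, and part (2) of the proposition give
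\begin{align}\label{e:upper}
m_k(2\rho_{k+1})\leq\tau_{(k)}\,e^{-Kd_k/2}\qquad\text{if $\tau_{(k)}$ is small depending on $K$.}
\end{align}
Let $\tau_{(k+1)}$ be the least number of the form $E^{-i}\tau_{(k)}$ with $m_k(2\rho_{k+1})\leq\eps\tau_{(k+1)}/2$. Taking $K=400$ in \eqref{e:upper} gives $\ell_{k+1}\geq2^{k+1}\ell$. By part (1), the $k$-th neck leads to a good neck with scale $\tau_{(k+1)}$ and radius $\rho_{k+1}$. This is the next neck.

By Hadamard's three circles theorem on complex lines, the logarithm of $\sup_{|s|<r}|w_k|$ is convex in $\log r$. This supremum is at most $\tau_{(k)}$ for $r=c_0\rho_k/4$. It is at least $m_k(2\rho_{k+1})$ for $r=2\rho_{k+1}$, and at most $m_k(\rho_{k+2}/2)$ for $r=c_0\rho_{k+2}/4$. Therefore \eqref{e:induct} gives
\begin{align}\label{e:three}
m_k(\rho_{k+2}/2)\geq m_k(2\rho_{k+1})\,\exp\Big(-\frac{N_kd_k}{d_k-C}\,(d_{k+1}+C)\Big)\,.
\end{align}

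We now transfer this to $m_{k+1}$. Let $\tau'$ be the largest number of the form $E^{-i}\tau_{(k)}$ that is less than $m_k(\rho_{k+2}/2)$. Suppose that $m_{k+1}(2\rho_{k+2})\leq\eps\tau'/2$. By part (1), the new neck leads to $(\tau',\rho_{k+2})$, and hence so does the $k$-th. Part (2) then gives $m_k(\rho_{k+2}/2)\leq\tau'$, contrary to the choice of $\tau'$. Thus
\[
m_{k+1}(2\rho_{k+2})\geq\frac{\eps}{2E}\,m_k(\rho_{k+2}/2)\,.
\]
We also have $m_k(2\rho_{k+1})\geq\frac\eps{2E}\,\tau_{(k+1)}$. Together with \eqref{e:three}, this gives the lower bound in \eqref{e:induct} for $k+1$, with $N_{k+1}=N_k\,(1+C/d_k)$. Since $\sum1/d_k=2/d$ is small, $N_{k+1}\leq2\ell^2$.

Thus \eqref{e:induct} holds for all $k$. For large $k$, this contradicts \eqref{e:upper} with $K=10\,\ell^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:uc}]
By Lemma \ref{l:slow}, there is a good neck with $\tau$ small and $\rho\geq\tau^{1/40}$. Lemma \ref{l:frequency} and the three circles theorem give $|w|\leq\tau e^{-c\ell^2}$ on the ball of radius $c_0\rho/8$.

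Intersect the domain of $w$ with a complex line through zero. The result is a convex planar domain containing the disk of radius $c_0\rho/4$. If $\delta\geq2\tau^{1/10}$, then each of its points in $(1-\delta)\rho\,\Omega$ is joined to the disk of radius $c_0\rho/8$ by a Harnack chain of $O(\log(2/\delta))$ disks. The harmonic measure of that disk at such a point is therefore at least $c\,\delta^{C_2}$, where $c>0$ and $C_2$ depend only on $c_0$. The two constants theorem, with $\delta=\ell^{-1/(2C_2)}$, gives
\[
m((1-\delta)\rho)\leq\tau\exp(-c\,\ell^{3/2})\leq\tau^3\,.
\]
By Proposition \ref{p:pinch}, the neck leads to $(\tau',(1-2\delta)\rho)$ for some $\tau'\in(\tau^2/E,\tau^2]$.

The new neck satisfies the same hypotheses, and $\ell$ has at least doubled. Repeating this, the numbers $\delta$ decrease geometrically. If the first $\tau$ is small, then the product of the factors $1-2\delta$ is at least $\frac12$.
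\end{proof}

\begin{Cor}\label{c:infinite}
If $X'$ is a direction sufficiently close to $X$ and $y_i\to X'$, then $|\Rm|(\bar y_i)$ is bounded, $S(\bar y_i)\to1$, and every pointed limit of $(M,g,\bar y_i)$ is a quotient of $\Sp^2\times\RR^2$.
\end{Cor}

\begin{proof}
Let $\tau_j$ and $\rho_j$ be the scales and radii in Theorem \ref{t:uc}. For large $i$, the measures of $y_i$ and $X$ at time $-\tau_0$ are close, so their centers are within distance $C\sqrt{\tau_0}$. By Lemma \ref{l:track}, the centers of $y_i$ move by $O(\sqrt{\tau_j})$ in the coordinate $s$ during the $j$-th step. As $\Lambda_0$ is large, they stay in $\{|s|\leq\rho_j/4\}$ up to and including the time $t_{y_i}$. In this region, as $j\to\infty$, we have $v\to0$ and $J_{\tau_j}U\to0$, and also $a\to0$ because the order is infinite. Hence the rescaled pulled back flows around $y_i$ subconverge to a round cylinder that becomes extinct at time zero. This is the claim, since $(M,g_t/|t|)$ is isometric to $(M,g)$.
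\end{proof}

\section{The curvature bound and the ends}

\begin{proof}[Proof of Theorem \ref{t:main}]
We first show that, for some $\alpha\in(0,1)$, every point with $f\geq1/\alpha$ and $|\Rm|\geq f^{1-\alpha}$ lies in a finger. If not, then there are $y_i\in Y$ with $t_{y_i}\to0$ and $|\Rm|(y_i)\geq|t_{y_i}|^{-2+1/i}$ such that no $\bar y_i$ lies in a finger. A subsequence converges to a singular direction $X$, and $|\Rm|(\bar y_i)\to\infty$. By Proposition \ref{p:spherical}, the direction $X$ is cylindrical. By Corollary \ref{c:infinite}, it has finite order. This contradicts Proposition \ref{p:finite}.

Since $S=f$ at critical points, every critical point outside a compact set lies in a finger. Lemma \ref{l:tree} shows that the critical set is compact. Each finger $D$ contains a critical point and has $\max_Df\leq2\min_Df$, so all fingers lie in one compact set. Thus $|\Rm|<f^{1-\alpha}$ outside a compact set, which gives \eqref{e:main}.

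The bound \eqref{e:main} descends from the universal cover to the original shrinker. There $|\nabla f|^2=f-S>0$ on $\{f\geq c\}$ for large $c$, and the flow of $\nabla f/|\nabla f|^2$ identifies this set with $\{f=c\}\times[c,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ends}]
We claim that a direction $X$ of finite order is isolated among singular directions. Suppose that $X_n\to X$, where the $X_n\neq X$ are singular. By (A), the Wasserstein distance between $\nu_{X_n;t}$ and $\nu_{X;t}$ stays bounded away from zero as $t\to0$. Hence there is $j_n$ such that the centers of $X_n$ at time $-\tau_{j_n}$ are farther than $2\kappa\rho_{j_n}$ from $z_{j_n}$. As $X_n$ is singular, we can choose $y_n$ so close to it that
\[
y_n\to X\,,\qquad j(y_n)\leq j_n\,,\qquad t_{y_n}/\tau_{j_n}\to0\,,\qquad\tau_{j_n}|\Rm|(y_n)\to\infty\,.
\]
This contradicts (1) in Lemma \ref{l:exit} and proves the claim. Spherical directions are isolated by Proposition \ref{p:spherical}.

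Let $\mathcal O$ be the set of directions that have a neighborhood on which the conclusion of Corollary \ref{c:infinite} holds. It is open, consists of singular directions, and contains every direction of infinite order. Any accumulation point of singular directions is singular, and has infinite order by the previous paragraph. Therefore $\mathcal O$ is also closed, and by compactness only finitely many singular directions lie outside it.

The directions of an end form the limit set of a nested family of connected sets, namely its intersections with $\{f>c\}$. The kernels depend continuously on the base point and form a precompact family, so this limit set is connected. It is thus either disjoint from $\mathcal O$, which gives (1), or contained in $\mathcal O$, which gives (2).
\end{proof}

\begin{thebibliography}{LOQW}

\bibitem[A]{A} S. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).

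\bibitem[AIK]{AIK} S. Angenent, J. Isenberg and D. Knopf, \emph{Degenerate neckpinches in Ricci flow}, J. Reine Angew. Math. 709 (2015).

\bibitem[B1]{B1} R. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem[B2]{B2} R. Bamler, \emph{Compactness theory of the space of super Ricci flows}, Invent. Math. 233 (2023).

\bibitem[B3]{B3} R. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.

\bibitem[BL]{BL} R. Bamler and Y. Lai, \emph{Cylindrical Ricci flows and the PDE-ODI principle}, arXiv:2611.29246.

\bibitem[BB]{BB} A. Bertellotti and R. Buzano, \emph{Geometric structure of ends of Ricci shrinkers}, preprint, 2025.

\bibitem[CCZ]{CCZ} H.-D. Cao, B.-L. Chen and X.-P. Zhu, \emph{Recent developments on Hamilton's Ricci flow}, Surveys in Differential Geometry XII (2008).

\bibitem[CRZ]{CRZ} H.-D. Cao, E. Ribeiro Jr. and D. Zhou, \emph{Four-dimensional complete gradient shrinking Ricci solitons}, J. Reine Angew. Math. 778 (2021).

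\bibitem[CZ]{CZ} H.-D. Cao and D. Zhou, \emph{On complete gradient shrinking Ricci solitons}, J. Differential Geom. 85 (2010).

\bibitem[Ch]{Ch} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009).

\bibitem[ChZ]{ChZ} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006).

\bibitem[CFSZ]{CFSZ} B. Chow, M. Freedman, H. Shin and Y. Zhang, \emph{Curvature growth of some 4-dimensional gradient Ricci soliton singularity models}, Adv. Math. 372 (2020).

\bibitem[CM1]{CM1} T.H. Colding and W.P. Minicozzi II, \emph{Optimal growth bounds for eigenfunctions}, arXiv preprint, 2021.

\bibitem[CM2]{CM2} T.H. Colding and W.P. Minicozzi II, \emph{Singularities of Ricci flow and diffeomorphisms}, Publ. Math. IH\'ES.

\bibitem[FMZ]{FMZ} F. Fang, J. Man and Z. Zhang, \emph{Complete gradient shrinking Ricci solitons have finite topological type}, C. R. Math. Acad. Sci. Paris 346 (2008).

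\bibitem[FL]{FL} H. Fang and Y. Li, \emph{Strong uniqueness of tangent flows at cylindrical singularities in Ricci flow}, preprint.

\bibitem[HZ]{HZ} Y. Huang and X. Zhao, \emph{On the rate of convergence of cylindrical singularity in mean curvature flow}, arXiv:2510.23499.

\bibitem[KW]{KW} B. Kotschwar and L. Wang, \emph{A uniqueness theorem for asymptotically cylindrical shrinking Ricci solitons}, J. Differential Geom. 126 (2024).

\bibitem[LOQW]{LOQW} F. Li, J. Ou, Y. Qu and G. Wu, \emph{Curvature estimates for gradient shrinking Ricci solitons}, arXiv:2611.11799.

\bibitem[LW1]{LW1} Y. Li and B. Wang, \emph{Heat kernel on Ricci shrinkers}, Calc. Var. Partial Differential Equations 59 (2020).

\bibitem[LW2]{LW2} Y. Li and B. Wang, \emph{Heat kernel on Ricci shrinkers (II)}, Acta Math. Sci. 44 (2024).

\bibitem[LW3]{LW3} Y. Li and B. Wang, \emph{On K\"ahler Ricci shrinker surfaces}, arXiv:2301.09784.

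\bibitem[MW1]{MW1} O. Munteanu and J. Wang, \emph{Smooth metric measure spaces with non-negative curvature}, Comm. Anal. Geom. 19 (2011).

\bibitem[MW2]{MW2} O. Munteanu and J. Wang, \emph{Geometry of shrinking Ricci solitons}, Compos. Math. 151 (2015).

\bibitem[MW3]{MW3} O. Munteanu and J. Wang, \emph{Structure at infinity for shrinking Ricci solitons}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem[Na]{Na} A. Naber, \emph{Noncompact shrinking four solitons with nonnegative curvature}, J. Reine Angew. Math. 645 (2010).

\bibitem[Ne]{Ne} A. Neishtadt, \emph{The separation of motions in systems with rapidly rotating phase}, J. Appl. Math. Mech. 48 (1984).

\bibitem[OW]{OW} J. Ou and G. Wu, \emph{Scalar curvature bounds and rigidity of Ricci shrinkers}, arXiv:2611.07381.

\bibitem[P]{P} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159; \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.

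\bibitem[T]{T} R. Tsiamis, \emph{Mean curvature flows with prescribed singular sets}, arXiv:2604.14139.

\bibitem[WW]{WW} G. Wei and W. Wylie, \emph{Comparison geometry for the Bakry--Emery Ricci tensor}, J. Differential Geom. 83 (2009).

\bibitem[Wy]{Wy} W. Wylie, \emph{Complete shrinking Ricci solitons have finite fundamental group}, Proc. Amer. Math. Soc. 136 (2008).

\end{thebibliography}

\end{document}
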